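\documentclass[english]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\f{\mathbb F}
\def\fbar{\overline{\mathbb F}}
\def\qbar{\overline{\mathbb Q}}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\O{\mathcal O}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cE{\mathcal E}
\def\cP{\mathcal P}
\def\SL{\operatorname{SL}}
\def\PSL{\operatorname{PSL}}
\def\PGL{\operatorname{PGL}}
\def\GL{\operatorname{GL}}
\def\SU{\operatorname{SU}}
\def\Aut{\operatorname{Aut}}
\def\End{\operatorname{End}}
\def\Gal{\operatorname{Gal}}
\def\diag{\operatorname{diag}}
\def\Div{\operatorname{div}}
\def\pr{\operatorname{pr}}
\def\Fr{\operatorname{Fr}}
\def\tr{\operatorname{tr}}

\title{Counterexamples to the arithmeticity of \'etale correspondences over finite fields}
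\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every positive characteristic we construct an \'etale correspondence without a core between projective curves over a finite field, such that every semisimple arithmetic $\ell$-adic local system preserved by it has finite monodromy. These correspondences preserve only potentially constant isogeny classes of Abelian varieties, and they do not lift modulo $p^2$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Hecke correspondences are the standard source of hidden symmetries of algebraic curves. Let $k$ be an algebraically closed field. A curve over $k$ is understood to be smooth, projective and connected. An \'etale correspondence is a diagram
\begin{equation}
\label{corr}
X\stackrel{f}{\longleftarrow}Z\stackrel{g}{\longrightarrow}Y
\end{equation}
of finite \'etale morphisms between curves of genus at least two. It is said to have a core if the subfield $k(X)\cap k(Y)$ of $k(Z)$ is larger than $k$. For $k=\C$ the correspondences without a core are described by Margulis's theorem on commensurators, as explained by Mochizuki (cf. \cite{margulis}, \cite{mochizuki1}):
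\begin{itemize}
\item
The curves $X$, $Y$ and $Z$ are uniformized by commensurable arithmetic Fuchsian groups, all coming from one quaternion algebra over a totally real field.
\item
Consequently, the adjoint representation of this algebra gives $\ell$-adic local systems on $X$ and on $Y$ which have infinite monodromy and become isomorphic on $Z$.
\end{itemize}
From now on let $k=\fbar_p$, so that \eqref{corr} descends to a finite field. Reductions of Shimura curves and Drinfeld modular varieties carry Hecke correspondences without a core. These preserve a family of Abelian varieties or of elliptic sheaves up to isogeny, and on a modular curve they also preserve the finite set of supersingular points. Following \cite{raju1}, a non-empty finite set $\Sigma\subset Z(k)$ is called a clump if it is a union of fibers of $f$ and also a union of fibers of $g$.

Krishnamoorthy asked in \cite{raju1} whether every \'etale correspondence without a core in characteristic $p$ is related to such modular examples, and whether it must have a clump. The known results point towards a positive answer. There is at most one clump (cf. \cite{hallouin}, \cite{raju1}, and \cite{bellaiche} for self-correspondences). Moreover, under additional hypotheses, a preserved local system of rank two forces the curves to be reductions of Shimura curves (cf. \cite{raju2}). The step which is missing from a characteristic $p$ version of Margulis's theorem is the construction of a preserved local system with infinite monodromy. We show that in general there is no arithmetic one, of any rank.

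Here a lisse $\qbar_\ell$-sheaf on a dense open subset of $X$ is called arithmetic if it is a subquotient of a lisse sheaf which descends to a finite subfield of $k$. This includes all sheaves of geometric origin.

\begin{thm}
\label{main}
For every prime $p$ there exists an \'etale correspondence \eqref{corr} over $k=\fbar_p$ which has no core and has the following properties:
\begin{itemize}
\item[(i)]
Let $\ell\neq p$, and let $\cL$ and $\cM$ be semisimple arithmetic lisse $\qbar_\ell$-sheaves on dense open subsets of $X$ and $Y$. If $f^*\cL$ and $g^*\cM$ are generically isomorphic, then $\cL$ and $\cM$ have finite monodromy.
\item[(ii)]
Let $A/k(X)$ and $B/k(Y)$ be Abelian varieties which become isogenous over $k(Z)$. Then $A$ becomes isogenous to a constant Abelian variety over a finite extension of $k(X)$.
\item[(iii)]
The diagram \eqref{corr} has no flat lifting to $W_2(k)$.
\end{itemize}
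\end{thm}

The examples are explicit. In characteristic two both $X$ and $Y$ are the curve $y^2+y=x^{17}$, and $f$ and $g$ have degree $17^2$.

Our building blocks are classical. They are quotients of the Hermitian curve (cf. \cite{GSX}), and hyperelliptic curves with large automorphism groups as studied by Roquette \cite{roquette} and by van der Geer and van der Vlugt \cite{vlugt}. We use an \'etale cover $C\rightarrow R$ such that each of $C$ and $R$ admits a large $p$-group of automorphisms with a single fixed point. A finite subset of $R$ which is compatible with both groups must satisfy two congruences, and these turn out to contradict each other. Section \ref{1st} carries this out for odd $p$, and section \ref{2nd} does so for $p=2$. The resulting correspondences have no clump, which gives a negative answer to the second of the above questions for projective curves over finite fields. In section \ref{conseq} we prove that each of (i), (ii) and (iii) follows from the absence of clumps. We do not know whether (i) remains true for sheaves which are not arithmetic.

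\section{First example}
\label{1st}

The first three subsections apply to every $p$. We write $v_p$ for the $p$-adic valuation, $g_C$ for the genus of a curve $C$, and $\mu_d\subset k^\times$ for the group of $d$th roots of unity. Notice that a correspondence with a core has a clump, namely the set of poles of a non-constant element of $k(X)\cap k(Y)$.

\subsection{On clumps}

By an invariant form of weight $w>0$ we mean a non-zero rational section $\omega$ of $\Omega_Z^{\otimes w}$ which can be written as $\omega=f^*\alpha=g^*\beta$. Since $f$ and $g$ are \'etale, the divisor of $\omega$ is a pull-back from $X$ as well as from $Y$. Hence, for $j\neq0$, the set $\Sigma_j$ of points at which $\omega$ has order $j$ is empty or a clump. These sets satisfy
\begin{equation}
\label{degree}
\sum_jj\,|\Sigma_j|=w(2g_Z-2)\neq0.
\end{equation}
In particular an invariant form gives rise to a clump. The link between clumps and invariant forms is taken from \cite{raju1}. We need the following refinement.

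\begin{lem}
\label{small}
If \eqref{corr} has a clump, then it has a clump $\Sigma$ with $v_p(|\Sigma|)\leq v_p(2g_Z-2)$.
\end{lem}
\begin{proof}
Let $\Sigma'$ be a clump, and put $a=2g_Z-2$ and $b=|\Sigma'|$. Regard $f(\Sigma')$ and $g(\Sigma')$ as reduced divisors. Both pull back to $\Sigma'$, so that $a\,f(\Sigma')-bK_X$ and $a\,g(\Sigma')-bK_Y$ have degree zero. Divisor classes of degree zero over $\fbar_p$ are torsion. Thus, for some $N>0$, there are forms $\alpha$ and $\beta$ of weight $Nb$ on $X$ and $Y$ whose divisors are $Na\,f(\Sigma')$ and $Na\,g(\Sigma')$. Their pull-backs differ by a constant, so an invariant form exists.

Choose an invariant form $\omega=f^*\alpha=g^*\beta$ of least weight $w$, and suppose that $p$ divides $w$. Write $\alpha=u\,(dt)^{\otimes w}$ with a separating element $t$ of $k(X)$. A change of $t$ multiplies $u$ by a $p$th power. Hence the $1$-form $\eta_X=du/u$ depends only on $\alpha$, and its formation commutes with separable pull-back. If $\eta_Y$ is attached to $\beta$ in the same way, then $f^*\eta_X=g^*\eta_Y$.

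If this $1$-form is non-zero, it is an invariant form of weight $1<w$. If it is zero, then $\alpha$ and $\beta$ are $p$th powers, and their unique $p$th roots define an invariant form of weight $w/p$. Both cases contradict the choice of $\omega$. So $p\nmid w$, and \eqref{degree} shows that one of the clumps $\Sigma_j$ has the required property.
\end{proof}

\subsection{A fiber product}
\label{product}

Let $C$ be a curve of genus at least two, and let $T$ and $F$ be subgroups of $\Aut(C)$ which act freely. Write $\phi:C\rightarrow R:=C/T$ and $\psi:C\rightarrow X:=C/F$ for the quotient maps, and fix $\iota\in\Aut(R)$. Put
$$Z:=\{(c_1,c_2)\in C\times C\mid\phi(c_1)=\iota(\phi(c_2))\}.$$
If $Z$ is connected, we obtain an \'etale correspondence with $Y=X$ by setting
\begin{equation}
\label{maps}
f:=\psi\circ\pr_1,\qquad g:=\psi\circ\pr_2.
\end{equation}
Suppose that $T$ is cyclic of order $d$ prime to $p$, and that $k(C)=k(R)(u^{1/d})$. Then Kummer theory shows that $Z$ is connected provided that the following holds:
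\begin{equation}
\label{kummer}
u^i\,(u\circ\iota^{-1})^j\mbox{ is a $d$th power in $k(R)$ only if }i\equiv j\equiv0\pmod d.
\end{equation}

\begin{lem}
\label{descend}
Assume that $Z$ is connected and that \eqref{maps} has a clump. Let $\Gamma\subset\Aut(C)$ be generated by $T$ and $F$. Then there is a non-empty finite set $S\subset R(k)$ such that:
\begin{itemize}
\item[(i)]
$v_p(|S|)\leq v_p(2g_R-2)$.
\item[(ii)]
$\phi^{-1}(S)$ is stable under $\Gamma$.
\item[(iii)]
If $\gamma\in\Gamma$ normalizes $T$ and induces $\bar\gamma\in\Aut(R)$, then $S$ is stable under $\bar\gamma$ and under $\iota\bar\gamma\iota^{-1}$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\Sigma$ be a clump as in lemma \ref{small}. It is a union of fibers of $\pr_1$, which are the orbits of $1\times T$. It is also a union of fibers of $\pr_2$, which are the orbits of $T\times1$. So $\Sigma$ is the inverse image of a set $S\subset R(k)$ under the $T\times T$-cover $\phi\circ\pr_1$. Now (i) follows from $|\Sigma|=|T|^2|S|$ and $2g_Z-2=|T|^2(2g_R-2)$. Furthermore
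$$\phi^{-1}(S)=\pr_1(\Sigma)=\psi^{-1}(f(\Sigma)),\qquad\phi^{-1}(\iota^{-1}S)=\pr_2(\Sigma)=\psi^{-1}(g(\Sigma)).$$
Thus both of these sets are stable under $T$ and under $F$, which gives (ii) and (iii).
\end{proof}

We will combine this with an obvious congruence. Say that a finite group $U$ acts almost freely on a curve if it fixes one point and acts freely on the complement. In this case every finite $U$-stable set has cardinality congruent to $0$ or $1$ modulo $|U|$.

\subsection{Some unitary groups}
\label{unitary}

Put $q=p^4$ and $n=q+1$. Since $n>2$ and $4\nmid n$, we can fix an odd prime divisor $r$ of $n$. The order of $p$ modulo $r$ is $8$, so that $r\geq17$. Let $\SU_2\subset\SL_2(\f_{q^2})$ be the stabilizer of the Hermitian form
$$h=z_0^n+z_1^n.$$
It is isomorphic to $\SL_2(\f_q)$, which is a perfect group. For $a\in\mu_n$ it contains the element $t(a):=\diag(a,a^{-1})$. We fix an element $\sigma\in\SU_2$ which does not preserve the subset $\{0,\infty\}$ of $\P^1$. Notice that $\sigma(\infty)\neq\infty$, because $0$ and $\infty$ are orthogonal to each other.

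\begin{lem}
\label{dickson}
If $1\neq a\in\mu_r$, then $t(a)$ and $\sigma t(a)\sigma^{-1}$ generate $\SU_2$.
\end{lem}
\begin{proof}
The images of these elements in $\PSL_2(\f_q)$ have odd order $r$ and different pairs of fixed points, so they do not commute. By Dickson's theorem (\cite[Hauptsatz II.8.27]{huppert}), a proper subgroup of $\PSL_2(\f_q)$ is of one of the following kinds:
\begin{itemize}
\item
It is cyclic or dihedral.
\item
Its order divides $q(q-1)$.
\item
It is isomorphic to $A_4$, $S_4$ or $A_5$.
\item
It is isomorphic to $\PSL_2(\f_{q_0})$ or $\PGL_2(\f_{q_0})$ for a proper subfield $\f_{q_0}$ of $\f_q$.
\end{itemize}
In groups of the first kind, elements of odd order commute. The other groups have order prime to $r$. So our elements generate $\PSL_2(\f_q)$, and the lemma follows because $\SU_2$ is perfect.
\end{proof}

\subsection{On two cyclic covers of the line}

For the rest of this section $p$ is odd. Then $n=2m$ with $m$ odd, and $r$ divides $m$. For $d\in\{2,m\}$ consider the curve
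$$C_d:\;w^d=h(z_0,z_1)$$
in the weighted projective plane $\P(1,1,n/d)$. It is a cyclic cover of $\P^1$ of degree $d$, totally ramified over the $n$ zeros of $h$ and unramified elsewhere. The group $\SU_2$ acts on $C_d$ through the coordinates $(z_0,z_1)$.

Let $U$ be a Sylow $p$-subgroup of $\SU_2$. It has order $q$, and its non-trivial elements have one and the same unique fixed point on $\P^1$. This point is a zero of $h$, since a unitary transformation which fixes an anisotropic line is diagonalizable. Therefore $U$ acts almost freely on both curves $C_d$.

We put $C:=C_m$ and $R:=C_2$. The latter is the hyperelliptic curve $y^2=x^n+1$, with
$$g_R=m-1,\qquad 2g_R-2=q-3.$$
For $b\in\mu_m$ the element $t(b)$ acts on $R$ by $(x,y)\mapsto(b^2x,y)$. On $C$ we let $\SU_2\times\mu_m$ act, the second factor by $w\mapsto\zeta w$.

Let $1\neq a\in\mu_m$. A fixed point of $(t(a),\zeta)$ on $C$ has $z_0=0$ or $z_1=0$. At such points $w/z_1^2$, respectively $w/z_0^2$, is non-zero, and it gets multiplied by $a^2\zeta$, respectively $a^{-2}\zeta$. So $(t(a),\zeta)$ has no fixed point unless $\zeta=a^{\pm2}$. As $m$ is odd and $r>3$, the two groups
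$$T:=\{(t(a),1)\mid a\in\mu_m\},\qquad F:=\{(\sigma t(a)\sigma^{-1},a)\mid a\in\mu_r\}$$
act freely on $C$.

\begin{lem}
\label{quotient1}
There is an isomorphism $C/T\cong R$ under which $(1,\zeta)$ induces $(x,y)\mapsto(\zeta x,y)$. If $\iota$ denotes the action of $\sigma$ on $R$, then $Z$ is connected.
\end{lem}
\begin{proof}
Choose $c,e\in k$ with $c^n=e^2=-\frac14$, and consider the $T$-invariant functions
$$x=\frac{c\,w}{z_0z_1},\qquad y=\frac{e\,(z_0^n-z_1^n)}{(z_0z_1)^m}.$$
With $z=z_0/z_1$ one has $x^m=c^m(z^m+z^{-m})$ and $y=e(z^m-z^{-m})$. Hence $y^2=x^n+1$, and $u:=z^m$ lies in $k(x,y)$. Since $k(C)=k(x,z)$ and $|T|=m$, the fixed field of $T$ is $k(x,y)$, and $k(C)=k(R)(u^{1/m})$. The assertion about $(1,\zeta)$ is clear from the formulas.

The zeros of $z$ are simple and form one $T$-orbit, and the same holds for its poles. All of these points are poles of $x$. Thus $\Div(u)=m(P-P')$, where $P$ and $P'$ are the two points of $R$ above $x=\infty$. The points $Q=\iota(P)$ and $Q'=\iota(P')$ are the two points above $\sigma(\infty)\neq\infty$.

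Suppose that \eqref{kummer} fails. Then there is a function $s$ with
$$\Div(s)=i(P-P')+j(Q-Q'),\qquad |i|,|j|\leq\tfrac{m-1}2,\quad(i,j)\neq(0,0).$$
The hyperelliptic involution changes the sign of this non-zero divisor. So $s\notin k(x)$, and therefore $k(R)=k(x,s)$. Riemann's inequality (\cite[Corollary 3.11.4]{stichtenoth}) now gives $g_R\leq\deg(s)-1\leq m-2$, which is false.
\end{proof}

\subsection{Conclusions}

\begin{thm}
\label{odd}
For odd $p$, the \'etale correspondence \eqref{maps} attached to the above $(C,T,F,\iota)$ has no clump.
\end{thm}
\begin{proof}
Let $\tilde\Gamma\subset\SU_2\times\mu_m$ be generated by $T$ and $F$. By lemma \ref{dickson} it maps onto $\SU_2$, so its commutator subgroup is $\SU_2\times1$. As $F$ maps onto $\mu_r$, it follows that $\tilde\Gamma$ contains $\SU_2\times\mu_r$.

Suppose that there is a clump, and let $S$ be as in lemma \ref{descend}. The group $1\times\mu_r$ commutes with $T$. By lemma \ref{quotient1} it acts on $R$ as the group $\{t(b)\mid b\in\mu_r\}$. Part (iii) of lemma \ref{descend} and lemma \ref{dickson} imply that $S$ is stable under $\SU_2$. By part (ii) the set $\phi^{-1}(S)$, which has $m|S|$ elements, is stable under $\SU_2$ too.

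The group $U$ acts almost freely on $R$ and on $C$. So each of the numbers $|S|$ and $m|S|$ is congruent to $0$ or $1$ modulo $q$. Neither is divisible by $q=p^4$, because $p\nmid m$ and $v_p(|S|)\leq v_p(q-3)\leq1$. We conclude that $m\equiv1\pmod q$, which is impossible as $1<m<q$.
\end{proof}

\section{Second example}
\label{2nd}

In this section $p=2$, so that $q=16$ and $n=r=17$ in the notation of subsection \ref{unitary}. Let $C$ be the Fermat curve
$$z_0^{17}+z_1^{17}+z_2^{17}=0.$$
It is acted on by the special unitary group $\SU_3\subset\SL_3(\f_{256})$ of its defining Hermitian form. Let $H\subset\SU_3$ be the copy of $\SU_2$ which acts on $(z_0,z_2)$ and fixes $z_1$, and regard $\sigma$ as an element of $H$. Put
$$T:=\{\diag(a,a^{-1},1)\mid a\in\mu_{17}\},\qquad F:=\sigma T\sigma^{-1}.$$
A non-trivial element of $T$ has three distinct eigenvalues, and the coordinate points do not lie on $C$. So $T$ and $F$ act freely.

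The $T$-invariant functions $x=z_0z_1/z_2^2$ and $y=(z_0/z_2)^{17}$ satisfy
$$y^2+y=x^{17}.$$
Since $k(C)=k(x,z_0/z_2)$, this is an equation for $R=C/T$, and $k(C)=k(R)(y^{1/17})$. The curve $R$ has genus $8$ and a single point $\infty$ at infinity. Its hyperelliptic involution $\kappa:(x,y)\mapsto(x,y+1)$ has no other fixed point.

\begin{thm}
\label{even}
Let $\iota$ be an automorphism of $R$ which lies over $x\mapsto x+1$. Then $Z$ is connected, and the \'etale correspondence \eqref{maps} attached to $(C,T,F,\iota)$ has no clump.
\end{thm}

The existence of $\iota$ is recalled in the next subsection, and the theorem is proved in subsection \ref{proof}.

\subsection{On two $2$-groups}

Put $B(v)=v+v^2+v^4+v^8$, so that $B(v)^2+B(v)=v^{16}+v$. For $b\in\f_{256}$ and $c^2+c=b^{17}$ the formula
$$\theta_{b,c}(x,y)=(x+b,\;y+B(b^{16}x)+c)$$
defines an automorphism of $R$. These are all the automorphisms which lie over translations by elements of $\f_{256}$. They form a group $\cP$ of order $512$, which contains $\iota$ and acts almost freely on $R$. For $\zeta\in\mu_{17}$ we write $\rho_\zeta(x,y)=(\zeta x,y)$.

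\begin{lem}
\label{extraspecial}
The group generated by the $\rho_\zeta$ and the $\iota\rho_\zeta\iota^{-1}$ contains $\cP$.
\end{lem}
\begin{proof}
Let $\zeta\neq1$. The image of our group in the affine group of the $x$-line contains $x\mapsto\zeta x$ and $x\mapsto\zeta x+1+\zeta$. So it contains the translations by all elements of $(1+\zeta)\f_2[\zeta]=\f_{256}$. It remains to see that our group contains $\kappa$. The commutator of $\theta_{b,c}$ and $\theta_{b',c'}$ adds the constant
$$B(b^{16}b'+b\,b'^{16})=\tr_{\f_{256}/\f_2}(b^{16}b')$$
to $y$. This constant equals $1$ for suitable $b$ and $b'$, so that $\kappa$ is a commutator.
\end{proof}

The second $2$-group is a Sylow subgroup $U$ of $\SU_3$. A change of coordinates over $\f_{256}$ brings $C$ into the form $\eta^{16}+\eta=\xi^{17}$. Then $U$ consists of the $4096$ maps
$$(\xi,\eta)\mapsto(\xi+b,\;\eta+b^{16}\xi+c),\qquad b,c\in\f_{256},\quad c^{16}+c=b^{17}.$$
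It visibly acts almost freely on $C$.

\begin{lem}
\label{three}
Let $H'\subset\SU_3$ be the copy of $\SU_2$ which acts on $(z_1,z_2)$ and fixes $z_0$. Then $H$ and $H'$ generate $\SU_3$.
\end{lem}
\begin{proof}
The stabilizer of $(0,1,0)$ in $\SU_3$ is $H$. So it is enough to move any vector $(v_0,v_1,v_2)\in\f_{256}^3$ of norm $1$ to $(0,1,0)$. Recall that $\SU_2$ acts transitively on the vectors of any given non-zero norm. Recall also that it can multiply a non-zero isotropic vector by any $\lambda\in\f_{16}^\times$.

If $v_1^{17}\neq1$, then $(v_0,v_2)$ has non-zero norm, and we use $H$ to achieve $v_0=0$. After that $(v_1,v_2)$ has norm $1$, and $H'$ moves it to $(1,0)$.

If $v_1^{17}=1$, we reduce to the previous case by means of $H'$. Namely, if $(v_1,v_2)$ has non-zero norm we can achieve $v_1=0$. Otherwise we multiply $(v_1,v_2)$ by some $\lambda\in\f_{16}^\times$ with $\lambda\neq1$, which replaces $v_1^{17}$ by $\lambda^2\neq1$.
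\end{proof}

\subsection{Proof of theorem \ref{even}}
\label{proof}

We first check \eqref{kummer} for $u=y$. We have $\Div(y)=17(P-\infty)$ with $P=(0,0)$, and the point $Q=\iota(P)$ lies over $x=1$. Suppose that $i(P-\infty)+j(Q-\infty)$ is principal, where $|i|,|j|\leq8$. Since $P+\kappa P\sim Q+\kappa Q\sim2\infty$, there is a function with divisor
$$|i|\,\tilde P+|j|\,\tilde Q-(|i|+|j|)\,\infty,\qquad\tilde P\in\{P,\kappa P\},\quad\tilde Q\in\{Q,\kappa Q\}.$$
Its pole order is at most $16$, whereas $x$ and $y$ have pole orders $2$ and $17$. So it is a polynomial in $x$, and its divisor is $\kappa$-invariant. This forces $i=j=0$. Hence $Z$ is connected.

Next we show that $\Gamma=\langle T,F\rangle$ contains $H$. The element $\diag(b^2,b^{-2},1)$ of $T$ acts on $C$ in the same way as $\diag(b^4,1,b^2)$. The latter fixes $z_1$ and acts on $(z_0,z_2)$ by $b^3t(b)$. So $\Gamma$ lies in $H\times\mu_{17}$, where $\mu_{17}$ acts on $(z_0,z_2)$ by scalars. By lemma \ref{dickson} it maps onto $H$, and therefore its commutator subgroup is $H$.

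Suppose that there is a clump, and let $S$ be as in lemma \ref{descend}. The element $\diag(b,1,b^{-1})$ of $H$ commutes with $T$ and induces $\rho_{b^3}$ on $R$. By part (iii) of that lemma and by lemma \ref{extraspecial}, the set $S$ is stable under $\cP$, and in particular under $\kappa$.

Now $\kappa$ is induced by the involution of $C$ which interchanges $z_0$ and $z_1$, and this involution conjugates $H$ to $H'$. So $\phi^{-1}(S)$ is stable under $H$ and $H'$. By lemma \ref{three} it is stable under $U$.

It follows that $|S|$ is congruent to $0$ or $1$ modulo $512$, and that $17|S|$ is congruent to $0$ or $1$ modulo $4096$. Since $v_2(|S|)\leq v_2(14)=1$, both residues are $1$. This gives $17\equiv1\pmod{512}$, which is absurd.
\qed

\section{On two consequences of the absence of clumps}
\label{conseq}

The results of this section apply to an arbitrary \'etale correspondence \eqref{corr} over $k=\fbar_p$. Together with theorems \ref{odd} and \ref{even} they prove theorem \ref{main}.

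\subsection{Local systems}

Let $X_0$ be a model of $X$ over a finite field $\f_Q$. Let $\cL_0$ be a geometrically irreducible lisse $\qbar_\ell$-sheaf on $X_0$ whose determinant has finite order. We use the following results.
\begin{itemize}
\item[(a)]
The Zariski closure of the image of $\pi_1(X_0)$ on $\cL_0$ has a semisimple neutral component (\cite[1.3.9, 1.3.12]{deligne}).
\item[(b)]
The characteristic polynomials of all Frobenius elements on $\cL_0$ have their coefficients in one number field. Their roots have absolute value $1$ at all archimedean places, and they are units at all finite places not above $p$ (\cite[Th\'eor\`eme VII.6]{lafforgue}).
\item[(c)]
For every isomorphism $\qbar_\ell\cong\qbar_p$ there is an irreducible overconvergent $F$-isocrystal on $X_0$ with the same characteristic polynomials as $\cL_0$ (\cite[Theorems 4.2.2, 4.4.1]{abe}).
\item[(d)]
The Newton polygon of a convergent $F$-isocrystal on $X_0$ is constant outside a finite set of points. If it is constant everywhere, then the isocrystal has a filtration by convergent sub-$F$-isocrystals with isoclinic quotients (\cite[Theorem 3.12, Corollary 4.2]{kedlaya}).
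\end{itemize}
As $X_0$ is projective, convergent and overconvergent $F$-isocrystals on it are the same. The use of jumping loci of Newton polygons as clumps follows \cite{raju2}, and the last step of the next proof is an argument of Koshikawa \cite{koshikawa}.

\begin{prop}
\label{sheaves}
An \'etale correspondence without a clump satisfies part (i) of theorem \ref{main}.
\end{prop}
\begin{proof}
Since $f$ and $g$ are \'etale, $\cL$ is ramified at $f(z)$ if and only if $\cM$ is ramified at $g(z)$. The finite set of these $z$ would be a clump if it were non-empty. So $\cL$ and $\cM$ extend to lisse sheaves on $X$ and $Y$.

Each irreducible summand of $\cL$ or $\cM$ is fixed by a power of Frobenius. Over a sufficiently large $\f_Q$ it therefore descends to a lisse sheaf whose determinant has finite order (\cite[1.3.4, 1.3.14]{deligne}). Let $\cL_0$ and $\cM_0$ be the direct sums of these descents.

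After enlarging $\f_Q$, the semisimple sheaves $f^*\cL_0$ and $g^*\cM_0$ are direct sums of geometrically irreducible ones. Restriction to an open subgroup does not change the neutral component in (a), so the determinants of these summands have finite order. Hence two such summands which are isomorphic over $k$ differ by a character of $\Gal(k/\f_Q)$ of finite order. After a further enlargement of $\f_Q$ we have $f^*\cL_0\cong g^*\cM_0$.

Fix an isomorphism $\qbar_\ell\cong\qbar_p$, and let $\cE$ be the direct sum of the isocrystals which (c) attaches to the summands of $\cL_0$. The Newton polygon of $\cE$ at a point is determined by the valuations of the Frobenius eigenvalues of $\cL_0$, divided by the degree of the point. Thus its value at $f(z)$ depends only on $g(z)$. The set of $z$ for which it differs from the generic polygon is finite by (d). This set is a union of fibers of $f$ and of $g$, so it is empty.

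By (d), every irreducible summand of $\cE$ is now isoclinic. Its slope is zero, because its determinant has finite order. Since the isomorphism $\qbar_\ell\cong\qbar_p$ was arbitrary, the Frobenius eigenvalues of $\cL_0$ are units at all places above $p$. By (b) and Kronecker's theorem they are roots of unity. They have bounded degree, so their orders divide a fixed integer $N$.

Chebotarev's theorem shows that $\gamma^N$ is unipotent for every $\gamma$ in the image of $\pi_1(X_0)$, and hence for every $\gamma$ in its Zariski closure. This closure is reductive and contains no non-trivial torus, so it is finite. The same argument applies to $\cM$.
\end{proof}

\begin{cor}
An \'etale correspondence without a clump satisfies part (ii) of theorem \ref{main}.
\end{cor}
\begin{proof}
We use the theorem of Zarhin and Mori (cf. \cite[Chapitre XII]{mori}): Over a finitely generated field of characteristic $p$ the rational Tate module of an Abelian variety is semisimple, and it determines the isogeny class.

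The Abelian varieties $A$ and $B$ descend to function fields over a finite field. Semisimplicity passes to the normal subgroup $\Gal(k(X)^{sep}/k(X))$, and likewise for $Y$. So proposition \ref{sheaves} applies to the two Tate modules. After a finite extension, the Galois action on $V_\ell A$ therefore factors through the Galois group of the field of constants. After a further extension we may specialize $A$ at a rational point of good reduction. The fiber, regarded as a constant Abelian variety, has the same rational Tate module as $A$, and so it is isogenous to $A$.
\end{proof}

\subsection{Liftings}

We write $\Fr$ for the absolute Frobenius and $K$ for the canonical bundle of any of our curves. The rank two bundle in the next proof is the one which Mochizuki attaches to a lifting in \cite{mochizuki2}.

\begin{prop}
An \'etale correspondence without a clump satisfies part (iii) of theorem \ref{main}.
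\end{prop}
\begin{proof}
Suppose that a lifting exists. The obstruction to lifting $\Fr$ to the given lifting of $X$ is a class $\xi_X\in H^1(X,K^{-p})$, cf. \cite{illusie}. It is non-zero, because a lifting of $\Fr$ would give a non-zero map $K^p\rightarrow K$. Local liftings of $\Fr$ extend uniquely along \'etale maps, so that $f^*\xi_X=g^*\xi_Y$. We obtain extensions
$$0\rightarrow K^{-p}\rightarrow E\rightarrow\O\rightarrow0$$
on $X$ and on $Y$, whose pull-backs to $Z$ we identify.

Put $E_e=\Fr^{e*}E$ for $e\geq0$. For a line bundle $N$, the kernel of $H^1(N)\rightarrow H^1(N^p)$ is a subquotient of $H^0(K\otimes N^p)$, because $\Fr_*\O/\O$ embeds into $\Fr_*K$. The latter space vanishes for $N=K^{-p^j}$ with $j\geq1$. Hence none of the extensions
$$0\rightarrow K^{-p^{e+1}}\rightarrow E_e\rightarrow\O\rightarrow0$$
splits. Recall that Harder--Narasimhan filtrations commute with finite \'etale pull-back.

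Assume first that some $E_e$ is not semistable, and let $N$ be its maximal destabilizing line bundle. Its degree exceeds that of $K^{-p^{e+1}}$, so the map $N\rightarrow\O$ is non-zero. This map is not an isomorphism, since the extension does not split. Its zero set on $Z$ is a pull-back from $X$ and from $Y$, so it is a clump.

Assume now that all $E_e$ are semistable. On each of $X$ and $Y$ we can twist $E$ to a strongly semistable bundle of degree zero. By the theorem of Lange and Stuhler \cite{lange}, some Frobenius pull-back of such a bundle over $\fbar_p$ is trivialized by a finite \'etale cover. So there is an $e$ such that $\End(E_e)$ becomes trivial on the common universal pro-\'etale cover $\tilde Z$ of $X$, $Y$ and $Z$.

Both $\pi_1(X)$ and $\pi_1(Y)$ act through finite quotients on the $k$-vector space $V=H^0(\tilde Z,\End(E_e))$. Their images generate a finite subgroup $G\subset\GL(V)$, because $k$ is algebraic over $\f_p$. The composite
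$$E_e\rightarrow\O=K^{-p^{e+1}}\otimes K^{p^{e+1}}\rightarrow E_e\otimes K^{p^{e+1}}$$
is a non-zero element $\theta$ of $V\otimes H^0(\tilde Z,K^{p^{e+1}})$, and it is fixed by both fundamental groups. For a general linear form $\lambda$ on $V$, the product
$$\prod_{\gamma\in G}\langle\gamma\lambda,\theta\rangle$$
is non-zero, and it descends to $X$ and to $Y$. It is an invariant form, so \eqref{degree} provides a clump in this case too.
\end{proof}

\begin{rem}
The absence of clumps also rules out any finite non-empty set of special points, such as a supersingular locus. More precisely, suppose that a function on $X(k)$ and a function on $Y(k)$ agree on $Z(k)$ and are constant outside finite sets. Then they are constant. This applies for instance to the Newton polygons of families of shtukas with fixed legs whose pull-backs to $Z$ are isogenous.
\end{rem}

\end{document}
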